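\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,times,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand\E{\mathbb E}
\newcommand\pr{\mathbb P}
\newcommand\eps{\varepsilon}
\newcommand\dd{\mathrm d}
\newcommand\Po{\mathrm{Po}}
\newcommand\Var{\mathrm{Var}}
\newcommand\cB{\mathcal B}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\asat{\alpha_{\mathrm{sat}}}
\newcommand\av[1]{\left\langle #1\right\rangle}

\begin{document}

\title{The number of solutions of random $k$-SAT in the condensed phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cavity method predicts that, just below the satisfiability threshold, the solutions of a random $k$-SAT formula condense on a few clusters. From that point on their number should obey the ``one-step replica symmetry breaking'' formula [Montanari, Ricci-Tersenghi, Semerjian 2008]. We prove this formula for every sufficiently large $k$, on an interval of densities that contains the whole predicted condensed phase and extends up to the satisfiability threshold. The proof determines the structure of a cluster in the planted model and carries it past condensation by a correlation inequality. It does not use the second moment method.
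\end{abstract}

\maketitle

\section{Introduction}

\noindent
{\em Let $\Phi_k(n,\alpha)$ be the conjunction of $\lfloor\alpha n\rfloor$ independent clauses over the variables $x_1,\ldots,x_n$, each uniformly distributed among the $2^k\binom nk$ disjunctions of $k$ literals on distinct variables. For a formula $F$ we write $S(F)$ for its set of solutions and $Z(F)=|S(F)|$. The parameters $k,\alpha$ do not depend on $n$, and `w.h.p.' means with probability $1-o(1)$ as $n\to\infty$.}

\medskip\noindent
The two most basic questions about a random formula are whether it has a solution and how many solutions it has. For large $k$ the first one was answered by Ding, Sly and Sun~\cite{DSS}, who determined the satisfiability threshold. The second one asks for the limit of $n^{-1}\ln Z(\Phi_k(n,\alpha))$. At densities near the threshold it has remained open for every $k\geq3$.

Statistical physics offers a precise conjecture~\cite{pnas,MRS}. At these densities the solutions fall into well-separated clusters. Up to the {\em condensation} density, exponentially many clusters contribute to $Z$, and $n^{-1}\ln Z$ should be given by the replica symmetric formula. Beyond it, a few exceptionally large clusters take over, and the answer should be the more involved {\em one-step replica symmetry breaking} (`1RSB') formula. The interpolation method~\cite{FL,PT} shows that this formula is an upper bound. The difficulty is to prove that so many solutions exist. Sly, Sun and Zhang~\cite{SSZ} accomplished this for random regular NAE-SAT, a model in which almost all variables have the same neighborhood and the two truth values are interchangeable. Random $k$-SAT has neither symmetry.

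Our starting point is the idea with which Bapst, Coja-Oghlan, Hetterich, Ra\ss mann and Vilenchik~\cite{Cond} located the condensation transition in random graph coloring. They study a cluster in the planted model, where most variables are frozen and the remaining constraints form a subcritical structure. The cluster is therefore a product of small pieces, and its size can be compared with the total number of solutions. In~\cite{Cond} this information passes to the random instance only up to condensation, where the planted model ceases to be a good approximation. We show that a one-sided comparison holds at every density, even if the clusters are reweighted by their sizes. This allows us to run the cavity method rigorously on the set of clusters.

\section{Results}

\subsection{The 1RSB formula}
Let $\asat$ be the supremum of all $\alpha$ such that $\Phi_k(n,\alpha)$ is satisfiable w.h.p. The first moment bound gives $\asat\leq2^k\ln2$. By~\cite{DSS}, for large $k$ this is a sharp threshold and $\asat=2^k\ln2-(1+\ln2)/2+o_k(1)$.

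A {\em survey} is a probability measure $P$ on $[0,1]$. It stands for the distribution, over a random cluster, of the fraction of solutions in that cluster that satisfy a given literal. Let $\cS$ be the compact space of surveys with the weak topology. Let $\cP$ be the set of probability measures $\pi$ on $\cS$ such that
$$\int\ln\Big(\int\mu\,\dd P(\mu)\Big)\,\dd\pi(P)>-\infty.$$
For $\pi\in\cP$ consider the following two-stage experiment. First, independently choose $r_1,r_2$ from $\Po(k\alpha/2)$ and surveys $P_{h,i,j},P_j$ from $\pi$. Second, independently draw $\mu_{h,i,j}$ from $P_{h,i,j}$ and $\mu_j$ from $P_j$. Write $\E_\mu$ for the expectation over the second stage alone, and set
\begin{equation}\label{eqAB}
A=\prod_{i=1}^{r_1}\Big(1-\prod_{j=1}^{k-1}(1-\mu_{1,i,j})\Big),\qquad
B=\prod_{i=1}^{r_2}\Big(1-\prod_{j=1}^{k-1}(1-\mu_{2,i,j})\Big).
\end{equation}
For $0<m\leq1$ the 1RSB functional is
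\begin{equation}\label{eqB}
\cB_\alpha(\pi,m)=\E\ln\E_\mu\big[(A+B)^m\big]-(k-1)\alpha\,\E\ln\E_\mu\Big[\Big(1-\prod_{j=1}^k(1-\mu_j)\Big)^m\Big].
\end{equation}
Both terms are finite, because $1-\prod_j(1-\mu_j)\geq\mu_1$ and $\pi\in\cP$.

\begin{theorem}\label{Thm_main}
There is $k_0$ such that for all $k\geq k_0$ and all $\alpha$ with
\begin{equation}\label{eqWindow}
(1-k^{-13})\,2^k\ln2\leq\alpha<\asat
\end{equation}
the sequence $n^{-1}\ln Z(\Phi_k(n,\alpha))$ converges in probability to
$$\phi_k(\alpha)=\inf_{0<m\leq1}\ \inf_{\pi\in\cP}\ \frac{\cB_\alpha(\pi,m)}m.$$
\end{theorem}

Condensation is predicted to occur at $2^k\ln2-\frac32\ln2+o_k(1)$~\cite{pnas,MRS}. Hence (\ref{eqWindow}) covers the predicted condensed phase with plenty of room to spare. At $m=1$ only the means of the surveys matter, and (\ref{eqB}) reduces to the replica symmetric functional.

\subsection{The fixed point problem}
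The physics prediction is usually phrased in terms of a distributional equation. Given the first stage of the above experiment, let $P^*$ be the survey defined by
$$\int f\,\dd P^*=\frac{\E_\mu[(A+B)^mf(A/(A+B))]}{\E_\mu[(A+B)^m]},$$
and let $\cT_{\alpha,m}(\pi)$ be the distribution of $P^*$. Write $\|\cdot\|$ for the total variation norm, normalised so that probability measures have norm one, and put $P^\circ=(\delta_0+\delta_1)/2$. We call $\pi\in\cP$ {\em frozen} if $\int\|P-P^\circ\|\,\dd\pi(P)\leq k^{-2}$. Thus, a typical literal is constant on most clusters, and it is true on about half of them.

\begin{theorem}\label{Thm_fix}
Under the assumptions of Theorem~\ref{Thm_main}, $\phi_k(\alpha)$ equals the infimum of $\cB_\alpha(\pi,m)/m$ over all $0<m\leq1$ and all frozen $\pi\in\cP$ with $\cT_{\alpha,m}(\pi)=\pi$.
\end{theorem}

We do not claim that the frozen fixed point is unique. The proof does not require it.

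\section{Discussion and related work}

\subsection{The satisfiability threshold}
Carenini~\cite{Car} recently proved that a limiting threshold exists for every $k\geq3$. Subsequent work bounds the variance of the hitting time and shows that the $3$-SAT threshold is computable~\cite{OAI}, characterises the threshold by the hierarchical zero-temperature M\'ezard--Parisi formula~\cite{Pan26}, and bounds it by the survey propagation prediction~\cite{AV}. Like~\cite{DSS}, these results concern the existence of solutions. Our proof uses none of them. We need~\cite{DSS} only to know where the interval (\ref{eqWindow}) ends.

\subsection{Counting solutions}
The limit of $n^{-1}\ln Z$ is known for random $2$-SAT~\cite{TwoSat}, and for $k\geq3$ up to the Gibbs uniqueness threshold~\cite{Uniq}, far below (\ref{eqWindow}). In both cases it is replica symmetric. Abbe and Montanari~\cite{AM} obtained concentration results for $\ln Z$. At positive temperature there is a variational formula over all exchangeable spin arrays~\cite{Pan13}, which does not say how many steps of symmetry breaking are required. Coja-Oghlan, M\"uller and Ravelomanana~\cite{CMR} proved that replica symmetry does break at low temperature close to $\asat$.

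The result nearest to ours is the formula of Sly, Sun and Zhang~\cite{SSZ} for random regular NAE-SAT, later refined by Nam, Sly and Sohn~\cite{NSS}. There the measure $\pi$ is concentrated on a single survey, and the lower bound comes from a second moment calculation. To our knowledge, Theorem~\ref{Thm_main} is the first proof of the 1RSB formula for the number of solutions in a model with fluctuating neighborhoods.

\subsection{The techniques}
Weighting a cluster by the $m$th power of its size is a standard device in physics~\cite{MPR,MRS}, and it underlies~\cite{SSZ}. Separating clusters by a first moment bound on pairs goes back to~\cite{MMZ,ART}. Our treatment of the planted cluster follows the plan of~\cite{Cond}, with a core argument as in~\cite{Barriers,ART}. We also use the Aizenman--Sims--Starr scheme~\cite{ASS} and the pinning lemma~\cite{Mon,CKPZ}. The strategy of establishing a crude overlap gap first and sharpening it by cavity arguments afterwards is Talagrand's, from his work on the $p$-spin model~\cite{Tal}. Comparisons between clauses of different lengths appear in~\cite{AM}.

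Three further steps make these tools work under hard constraints. They are the monotone comparison with the planted model (Section~\ref{Sec_planted}), a self-improving bound on the effect of one clause (Section~\ref{Sec_loss}), and a contraction estimate for the 1RSB recursion in a Hellinger-type distance (Section~\ref{Sec_contr}). The last of these needs no preprocessing of atypical variables.

\bigskip\noindent
{\em In the rest of the paper $k$ is large, $\alpha$ satisfies (\ref{eqWindow}), and
$$\eps=k^{-6},\qquad d=k\alpha/2\leq k2^{k-1}.$$
To tilt a probability measure by a function means to multiply by that function and to normalise. If $C$ is a list of $\Po(\lambda)$ independent items and $a$ is one more, then (see~\cite{LP})
\begin{equation}\label{eqPoisson}
\begin{gathered}
\E\sum_{b\in C}f(C,b)=\lambda\,\E f(C+a,a),\qquad
\frac{\dd}{\dd\lambda}\E f(C)=\E[f(C+a)-f(C)],\\
\Var f(C)\leq\lambda\,\E[(f(C+a)-f(C))^2].
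\end{gathered}
\end{equation}
The first of these is Mecke's formula and the last is the Poincar\'e inequality.}

\section{Outline}\label{Sec_outline}

We mostly work with the formula $\Phi_n$ that contains each $k$-clause on $x_1,\ldots,x_n$ independently $\Po(\lambda_n)$ times, where $\lambda_n=\alpha k!\,2^{-k}n^{1-k}$. Its expected number of clauses is $\alpha n+O(1)$, and each literal occurs in a Poisson number of clauses with mean $d-o(1)\leq d$. For fixed $j\geq0$ let $\Phi_{n,j}$ be the formula on $n$ variables with intensity $\lambda_{n+j}$. It is what remains of $\Phi_{n+j}$ when the last $j$ variables are deleted along with their clauses.

\subsection{The upper bound}
The following is due to Franz and Leone~\cite{FL} and Panchenko and Talagrand~\cite{PT}. Section~\ref{Sec_ground} contains a short proof that is valid for either parity of $k$.

\begin{proposition}\label{Prop_upper}
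For every $\xi>0$ we have $n^{-1}\ln Z(\Phi_k(n,\alpha))\leq\cB_\alpha(\pi,m)/m+\xi$ w.h.p., for any fixed $\pi\in\cP$ and $0<m\leq1$.
\end{proposition}

As $\alpha<\asat$, it follows that $\phi_k(\alpha)\geq0$. Letting all surveys equal $\delta_1$ shows that $\phi_k(\alpha)\leq\ln2$.

\subsection{Weighted clusters}
Call a formula $F$ {\em separated} if the relative Hamming distance of any two of its solutions lies in $[0,\eps]\cup[\frac12-\eps,\frac12+\eps]$. In this case being at distance at most $\eps$ is an equivalence relation on $S(F)$, whose classes are the {\em clusters} of $F$. If $S(F')\subset S(F)$, then $F'$ is separated too, and its clusters are the non-empty intersections of $S(F')$ with the clusters of $F$.

\begin{lemma}\label{Lemma_sep}
The formula $\Phi_{n,j}$ is separated with probability $1-\exp(-\Omega(n))$.
\end{lemma}

A {\em weight} is a function $w$ with $w(0)=0$ such that on the positive integers $w(z)$ is positive and non-decreasing while $w(z)/z$ is non-increasing. Weights are subadditive. For a separated $F$, a cluster $\gamma$ and $\sigma\in\gamma$ let
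$$\Xi(F)=\sum_{\gamma'}w(|\gamma'|),\qquad\nu_F(\gamma)=\frac{w(|\gamma|)}{\Xi(F)},\qquad p_F(\sigma)=\frac{\nu_F(\gamma)}{|\gamma|}.$$
We put $p_F(\sigma)=0$ if $\sigma\notin S(F)$. If $F$ is unsatisfiable or not separated, then $\nu_F$ and $p_F$ are zero. The definitions give the following at once.

\begin{fact}\label{Fact_mono}
Let $S(F')\subset S(F)$. Then $p_{F'}(\sigma)\geq p_F(\sigma)$ for all $\sigma\in S(F')$. If $F$ is separated, then $\Xi(F')\leq\Xi(F)$.
\end{fact}

A variable is {\em free} in $\gamma$ if it is not constant on $\gamma$. A clause of $F$ is {\em live} if none of its literals is true throughout $\gamma$. Join two free variables if they occur in a common live clause. The {\em components} of $\gamma$ are the components of this graph, with every non-free variable forming a component by itself. If $\gamma$ has at most $\eps n$ free variables, then every solution with the right values on the non-free variables belongs to $\gamma$. Hence, in this case
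\begin{equation}\label{eqProduct}
\text{the uniform distribution on $\gamma$ is a product over the components of $\gamma$.}
\end{equation}
In Section~\ref{Sec_planted} we derive the next two statements from the planted model.

\begin{proposition}\label{Prop_cluster}
Let $\nu=\nu_{\Phi_{n,j}}$ and let $v$ be a variable. Uniformly over all weights,
$$\E\,\nu\{\gamma:\gamma\text{ has more than $\eps n$ free variables}\}=o(1),$$
$$\lim_{K\to\infty}\limsup_{n\to\infty}\ \E\,\nu\{\gamma:\text{the component of $v$ has more than $K$ variables}\}=0.$$
\end{proposition}

\begin{corollary}\label{Cor_many}
Let $\cN(F)$ be the number of clusters of $F$, and $\cN(F)=2^n$ if $F$ is not separated. There is $c=c(k,\alpha)\in(0,1)$ such that $\E\ln(1+\cN(\Phi_n))\geq cn$ for large $n$.
\end{corollary}

\subsection{The cost of a clause}
A single clause might conceivably destroy almost all of $\Xi$. We show that this is unlikely so long as no single cluster is dominant. Suppose that $L$ satisfies
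\begin{equation}\label{eqLevel}
w(2^n)\leq\eps\exp(L).
\end{equation}
For a separated $F$ and a clause $a$ of any length let
$$Y(F)=\max\{\ln\Xi(F),L\},\qquad\Lambda(F,a)=Y(F)-Y(F\wedge a).$$
If $F$ is not separated, let $Y(F)=L$ and $\Lambda(F,a)=0$. Observe that $L\leq Y\leq L+n$ and $0\leq\Lambda\leq n$.

\begin{proposition}\label{Prop_loss}
There is $K=K(k)$ such that the following holds for large $n$, uniformly in $\alpha$ and in $w,L$ subject to (\ref{eqLevel}). Let $R$ be a fixed formula that involves at most $n^{1/3}$ variables. Independently of $\Phi_{n,j}$, let $a$ be a random clause of length $k-1$ or $k$, or a random literal whose variable does not occur in $R$. Then $\E[\Lambda(\Phi_{n,j}\wedge R,a)^2]\leq K$.
\end{proposition}

\noindent The proof is in Section~\ref{Sec_loss}.

\subsection{Growing the formula}\label{Sec_grow}
Let $\phi$ be the minimum of $1$ and the infimum in Theorem~\ref{Thm_fix}, with $\inf\emptyset=\infty$. Thus, $0\leq\phi_k(\alpha)\leq\phi\leq1$. We are going to increase the number of variables from $n_0=\lceil\zeta N\rceil$ to $N$, where $\zeta\in(0,1)$ is fixed and $N\to\infty$. At time $n$ a cluster of size $z$ receives roughly the weight $\min\{1,z\exp(-\phi(n-n_0))\}$. The cap ensures that no cluster dominates while $\Xi$ is exponentially large.

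To be precise, let $\eta=c\zeta/7$ and $g(x)=\eta x-(1-2\eta)\eta\ln(1+\exp(-x/\eta))$. Then
\begin{equation}\label{eqg}
\eta\leq g'\leq1-\eta,\qquad|g''|\leq1/\eta,\qquad g(0)\geq-\eta,\qquad g(x)\leq\eta+\min\{x,0\}\ \text{ for }|x|\leq1.
\end{equation}
Choose $t\in[0,N^{-1/2}]$ uniformly and independently of everything else. For $n_0\leq n\leq N$ and $z>0$ let
$$w_n(z)=z^t\exp\Big(N\,g\Big(\frac{\ln z-\phi\cdot(n-n_0)}N\Big)\Big),\qquad L=2\eta N.$$
For large $N$ this is a weight and (\ref{eqLevel}) holds. Write $Y_n$ for the resulting function $Y$, and call $n$ {\em good} if $\E Y_n(\Phi_n)\geq4\eta N$. The Poincar\'e inequality, Proposition~\ref{Prop_loss} and Lemma~\ref{Lemma_sep} show that $Y_n(\Phi_n)$ has variance $O(N)$ given $t$. Changing $t$ alters it by at most $\sqrt N$. Hence,
\begin{equation}\label{eqRich}
\text{if $n$ is good, then $Y_n(\Phi_n)\geq3\eta N$ w.h.p.}
\end{equation}
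The main step, which occupies Sections~\ref{Sec_contr} and~\ref{Sec_cavity}, is

\begin{proposition}\label{Prop_drift}
Uniformly over all $n_0<n\leq N$ such that $n-1$ is good, $\E Y_n(\Phi_n)\geq\E Y_{n-1}(\Phi_{n-1})-o(1)$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{Thm_main} and~\ref{Thm_fix}]
By (\ref{eqg}) we have $w_{n_0}(z)\geq\exp(-\eta N)$ for $z\geq1$. So Corollary~\ref{Cor_many} and Lemma~\ref{Lemma_sep} give $\E Y_{n_0}(\Phi_{n_0})\geq cn_0-\eta N-2\geq5\eta N$. By induction, Proposition~\ref{Prop_drift} shows that all $n\in[n_0,N]$ are good if $N$ is large. In particular, $Y_N(\Phi_N)\geq3\eta N$ w.h.p.

Obtain $\Phi'$ from $\Phi_N$ by adding random clauses so as to raise the density to $\alpha+N^{-1/3}$. By (\ref{eqPoisson}), Lemma~\ref{Lemma_sep} and Proposition~\ref{Prop_loss}, this lowers $Y_N$ by $O(N^{2/3})$ in expectation. Hence w.h.p.\ $\Phi'$ is separated and, by (\ref{eqg}),
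$$\exp(2\eta N)<\Xi(\Phi')\leq\exp\big(\eta N+\sqrt N-\phi\cdot(N-n_0)\big)\,Z(\Phi').$$
Since $\Phi'$ has more than $\alpha N$ clauses w.h.p., we get $\ln Z(\Phi_k(N,\alpha))\geq\phi\cdot(N-n_0)$ w.h.p. Now let $\zeta\to0$ and compare with Proposition~\ref{Prop_upper}. We find that $\phi=\phi_k(\alpha)$ and that $N^{-1}\ln Z$ converges to this number in probability. As $\phi_k(\alpha)<1$, the number $\phi$ equals the infimum in Theorem~\ref{Thm_fix}.
\end{proof}

\section{Groundwork: interpolation and the first moment}\label{Sec_ground}

\subsection{Proof of Proposition~\ref{Prop_upper}}
Fix $b\in(0,1)$. Let $\cB^b$ be the functional (\ref{eqB}) with each product of factors $1-\mu$ in (\ref{eqAB}) and (\ref{eqB}) multiplied by $b$. Write it as $\cB^b=\cB_1^b-(k-1)\alpha\cB_2^b$.

For $s\in[0,1]$ take $\Po(s\alpha n)$ random $k$-clauses and $\Po((1-s)k\alpha n)$ {\em fields}. A field consists of a random literal $\ell$ and $k-1$ surveys chosen from $\pi$, from which $\mu_1,\ldots,\mu_{k-1}$ are drawn. For a clause let $y(\sigma)$ be the indicator that $\sigma$ violates it. For a field let $y(\sigma)=\mathbf 1\{\sigma\text{ falsifies }\ell\}\prod_i(1-\mu_i)$. Put $Z_s=\sum_\sigma\prod_y(1-by(\sigma))$ and $\varphi(s)=\E\ln\E_\mu[Z_s^m]$. Then $\varphi(0)=n\cB_1^b$ and $\varphi(1)=m\E\ln Z_1$.

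Let $\E^*$ be $\E_\mu$ tilted by $Z_s^m$, and let $\av\cdot$ be the Gibbs average over $\sigma$. We have $(1-bx)^m=1-\sum_{j\geq1}c_jx^j$ with $c_j\geq0$ and $\sum_jc_j<1$. Thus, one more factor $1-by$ changes $\ln\E_\mu[Z_s^m]$ by
$$\ln\E^*[(1-b\av y)^m]=-\sum_{r\geq1}\frac1r\sum_{j_1,\ldots,j_r\geq1}\ \prod_{i=1}^rc_{j_i}\E^*[\av y^{j_i}].$$
Fix $j_1,\ldots,j_r$. Take $r$ independent samples from $\E^*$ and draw $j_i$ assignments from the $i$th Gibbs measure. Let $X$ be the fraction of literals that all these assignments falsify, and let $x=\int\prod_i\int(1-\mu)^{j_i}\,\dd P(\mu)\,\dd\pi(P)$. The mean of $\prod_i\E^*[\av y^{j_i}]$ is $\E[X^k]+O(1/n)$ for a new clause and $x^{k-1}\E X$ for a new field. The analogous expansion of $\cB^b_2$ has $x^k$ in this place. Because $X^k-kXx^{k-1}+(k-1)x^k\geq0$ for $X,x\geq0$, (\ref{eqPoisson}) yields $\varphi'(s)+(k-1)\alpha n\cB_2^b\leq O(1)$. Consequently, $m\E\ln Z_1\leq n\cB^b+O(1)$.

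One clause changes $\ln Z_1$ by at most $-\ln(1-b)$. Hence $\Var\ln Z_1=O(n)$, and passing to exactly $\lfloor\alpha n\rfloor$ clauses changes $\ln Z_1$ by $o(n)$ w.h.p. Finally, $Z\leq Z_1$, and $\cB^b\to\cB_\alpha(\pi,m)$ as $b\to1$ by dominated convergence. \qed

\subsection{Proof of Lemma~\ref{Lemma_sep}}
At least $(2-(1-x)^k)\binom nk$ clauses are violated by one of two given assignments at relative distance $x$. Let $h$ be the binary entropy function. By (\ref{eqWindow}), the expected number of pairs of solutions at distance $x$ is at most $\exp(nf(x)+O(1))$, where
$$f(x)=h(x)-(1-(1-x)^k)\ln2+2k^{-13}.$$
If $\eps\leq x\leq k^{-1/2}$, then $h(x)\leq x(1+6\ln k)$ and $1-(1-x)^k\geq x\sqrt k/2$. If $k^{-1/2}\leq x\leq1/4$, then $h(x)\leq h(1/4)<\ln2$ and $(1-x)^k\leq\exp(-\sqrt k)$. If $x\geq1/4$ and $|x-1/2|\geq\eps$, then $h(x)\leq\ln2-2k^{-12}$ and $(1-x)^k\leq(3/4)^k$. In each case $f(x)\leq-k^{-13}$, and the lemma follows from Markov's inequality. \qed

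\section{The planted model}\label{Sec_planted}

In this section $\Phi=\Phi_{n,j}$. For any formula $F$ and $\sigma\in S(F)$ let $W(F,\sigma)$ be the set of variables on which $\sigma$ differs from some solution at relative distance at most $\eps$. If $F$ is separated, these are the free variables of the cluster of $\sigma$. Adding clauses that $\sigma$ satisfies can only shrink $W(F,\sigma)$.

The {\em planted formula} $\Phi^\sigma$ is $\Phi$ conditioned on $\sigma\in S(\Phi)$. Equivalently, we just omit the clauses that $\sigma$ violates. The distribution of $W^*=W(\Phi^\sigma,\sigma)$ does not depend on $\sigma$ and is invariant under permutations of the variables.

\subsection{The core}

\begin{lemma}\label{Lemma_core}
W.h.p.\ we have $|W^*|\leq\eps n$.
\end{lemma}
\begin{proof}
A variable {\em supports} a clause if it contributes the only literal that is true under $\sigma$. The sets of clauses that different variables support are independent, and their sizes are Poisson with mean between $k/2$ and $k$. So w.h.p.\ the set $W_0$ of variables that support at most two clauses has size at most $\eps n/20$.

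Call a non-empty set $T$ of variables {\em dense} if at least $0.9|T|$ of its members support two clauses that each contain a further member of $T$. If $|T|=s$, then for a given member the number of such clauses is Poisson with mean at most $k^2s/n$. Hence the expected number of dense sets of size at most $\eps n$ is bounded by
$$\sum_{1\leq s\leq\eps n}\binom ns2^s\Big(\frac{k^2s}n\Big)^{1.8s}\leq\sum_{1\leq s\leq\eps n}\big(2\mathrm ek^{3.6}(s/n)^{0.8}\big)^s=o(1).$$
Assume that there is none. Starting from $W_0$, keep adding variables that support two clauses which both meet the current set. The process stops at a set $W_1$ of size less than $\lfloor\eps n\rfloor$, as it would otherwise create a dense set. Every variable outside $W_1$ supports two clauses that avoid $W_1$.

Now let $\tau$ be a solution at distance at most $\eps$ from $\sigma$, and let $T$ be the set of variables outside $W_1$ where $\sigma,\tau$ differ. A clause that avoids $W_1$ and is supported by a member of $T$ must contain another member of $T$, since $\tau$ satisfies it. Thus $T$ is dense unless it is empty. We conclude that $W^*\subset W_1$.
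\end{proof}

\subsection{Monotone planting}

\begin{lemma}\label{Lemma_transfer}
Let $R$ be a fixed formula and let $f\geq0$ be a non-decreasing function of a set of variables. Then for every weight
$$\E\sum_\sigma p_{\Phi\wedge R}(\sigma)f(W(\Phi,\sigma))\leq\E f(W^*).$$
\end{lemma}
\begin{proof}
Fix $\sigma\in S(R)$. The multiplicities of the clauses of $\Phi^\sigma$ are independent. By Fact~\ref{Fact_mono}, $p_{\Phi^\sigma\wedge R}(\sigma)$ is a non-decreasing function of them, whereas $f(W(\Phi^\sigma,\sigma))$ is non-increasing. By Harris' inequality~\cite{Harris} two such functions have non-positive covariance. Multiplying by $\pr[\sigma\in S(\Phi)]$, we obtain
$$\E[p_{\Phi\wedge R}(\sigma)f(W(\Phi,\sigma))]\leq\E[p_{\Phi\wedge R}(\sigma)]\cdot\E f(W^*).$$
Now sum over $\sigma$ and use $\sum_\sigma p_{\Phi\wedge R}(\sigma)\leq1$.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_cluster}}
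The first assertion follows from Lemmas~\ref{Lemma_core} and~\ref{Lemma_transfer}. The second one needs more care, because an extra clause may join two components.

Fix $r\geq1$. A {\em path} is a sequence $v=v_0,a_1,v_1,\ldots,a_r,v_r$ of distinct variables and $k$-clauses such that $v_{i-1},v_i$ occur in $a_i$ and the clauses have no other variables in common. The $k-2$ further literals of each $a_i$ are its {\em side literals}. The path is {\em open} for $(F,\sigma)$ if $v_1,\ldots,v_r\in W(F,\sigma)$ and every side literal is false under $\sigma$ or has its variable in $W(F,\sigma)$.

W.h.p.\ the depth-$(r+1)$ neighborhood of $v$ in $\Phi$ is acyclic, and its size is bounded in probability. If it is acyclic and the component of $v$ in the cluster of $\sigma$ is not contained in it, then $\Phi$ contains a path that is open for $(\Phi,\sigma)$. Thus, it suffices to show that
\begin{equation}\label{eqPaths}
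\E\sum_\sigma p_\Phi(\sigma)\cdot\#\{\text{paths in $\Phi$ that are open for }(\Phi,\sigma)\}\leq2^{-r}+o(1).
\end{equation}
The intensities of all possible paths add up to at most $(2dk)^r$. Further, a path that is open for $(\Phi\wedge a_1\wedge\cdots\wedge a_r,\sigma)$ is open for $(\Phi,\sigma)$. Hence, by Mecke's formula the left side of (\ref{eqPaths}) is at most
$$(2dk)^r\,\E\sum_\sigma p_{\Phi\wedge a_1\wedge\cdots\wedge a_r}(\sigma)\mathbf 1\{\text{the path is open for }(\Phi,\sigma)\},$$
where now the path is uniformly random and independent of $\Phi$. Fact~\ref{Fact_mono} implies that $p_{\Phi\wedge a_1\wedge\cdots\wedge a_r}\leq\sum_Rp_{\Phi\wedge R}$, where $R$ ranges over the $k^r$ conjunctions of one literal from each $a_i$.

List the side literals of each clause in random order and fix the positions that make up $R$. Condition on the literals in these positions and on those of $v_0,\ldots,v_r$. At least $(k-3)r$ side literals remain random, and $p_{\Phi\wedge R}$ does not depend on them. Averaging over them bounds the indicator by $f(W(\Phi,\sigma))+o(1)$, with
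$$f(W)=\mathbf 1\{v_1,\ldots,v_r\in W\}\Big(\frac12+\frac{|W|}{2n}\Big)^{(k-3)r}.$$
By Lemma~\ref{Lemma_core} and symmetry, $\E f(W^*)\leq\eps^r((1+\eps)/2)^{(k-3)r}+o(1)$. So Lemma~\ref{Lemma_transfer} bounds the left side of (\ref{eqPaths}) by $(2dk^2\eps\,2^{4-k})^r+o(1)\leq(16k^{-3})^r+o(1)$. \qed

\subsection{Proof of Corollary~\ref{Cor_many}}
Pick $\alpha'\in(\alpha,\asat)$ and consider $\Phi_n$ at any density in $[\alpha,\alpha']$. It is satisfiable and separated w.h.p. Proposition~\ref{Prop_cluster}, with $w(z)=1$ for $z\geq1$, shows that w.h.p.\ all but a $o(1)$ fraction of the clusters have at most $\eps n$ free variables. A random $k$-clause $a$ is false throughout such a cluster with probability at least $2^{-k-1}$. Moreover, $\cN'=\cN(\Phi_n\wedge a)$ never exceeds $\cN=\cN(\Phi_n)$, and $\ln(1+\cN)-\ln(1+\cN')\geq(\cN-\cN')/(2\cN)$ if $\cN\geq1$. By (\ref{eqPoisson}), the non-negative quantity $\E\ln(1+\cN)$ therefore decreases in the density at rate at least $(1-o(1))2^{-k-2}n$. Integrating over $[\alpha,\alpha']$ and using Fatou's lemma completes the proof. \qed

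\section{The cost of a clause}\label{Sec_loss}

We prove Proposition~\ref{Prop_loss} by playing two bounds against each other. A clause is costly only if all of its literals are. Conversely, a literal is costly only if the clauses that contain its negation are.

\begin{lemma}\label{Lemma_unbiased}
Let $F$ be separated. Choose a cluster from a distribution whose atoms have mass at most $\eps$, and then a uniform solution in it. Let $p(\ell)$ be the probability that this solution satisfies $\ell$. Then $n^{-1}\sum_i(2p(x_i)-1)^2\leq3\eps$.
\end{lemma}
\begin{proof}
The left side is the mean of $1-2x$, where $x$ is the relative distance of two independent samples. These lie in the same cluster with probability at most $\eps$, and otherwise $1-2x\leq2\eps$.
\end{proof}

\begin{corollary}\label{Cor_unbiased}
For every $F$, at most a $6\eps$ fraction of the literals $\ell$ satisfy $\Lambda(F,\ell)>2$.
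\end{corollary}
\begin{proof}
We may assume that $F$ is separated and that $\ln\Xi(F)>L$. Then Lemma~\ref{Lemma_unbiased} applies to $\nu_F$ by (\ref{eqLevel}), so at most a $6\eps$ fraction of the literals have $p(\ell)<1/4$. As $w(z)/z$ is non-increasing, $\Xi(F\wedge\ell)\geq p(\ell)\Xi(F)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_loss}]
Consider formulas $F=\Phi^{-U}\wedge R$, where $U\subset V$ are fixed sets of variables, $R$ is a fixed formula on $V$, and $\Phi^{-U}$ consists of the clauses of $\Phi_{n,j}$ that avoid $U$. Call a literal {\em fresh} if its variable is not in $V$. Let $M(s)$ be the supremum of $\E[\Lambda(F,\ell)^2]$ over all such $F$ with $|V|\leq s$ and all fresh $\ell$.

Suppose that $|V|\leq s\leq\sqrt n$, and let $a$ be an independent random clause of length $k-1$ or $k$ that avoids $U$. Then $\Lambda(F,a)\leq\min_{\ell\in a}\Lambda(F,\ell)$. For $x\geq2$ let $2nq(x)$ be the number of fresh literals with $\Lambda(F,\ell)>x$. Corollary~\ref{Cor_unbiased} gives $q(x)\leq6\eps$, whence
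$$\pr[\Lambda(F,a)>x\mid F]\leq(2q(x)+2n^{-1/2})^{k-1}\leq k^{-k}q(x)+n^{-2}.$$
Integrating against $2x\,\dd x$ over $[2,n]$, we obtain
\begin{equation}\label{eqLoss1}
\E[\Lambda(F,a)^2]\leq5+k^{-k}M(s).
\end{equation}

Next, let $\ell$ be a fresh literal with variable $v$. Let $C=(a_1,\ldots,a_r)$ list the clauses of $F$ that contain $\neg\ell$, in random order and with $\neg\ell$ removed. Define $C'$ in the same way from the clauses that contain $\ell$. Flipping $v$ maps $S(F\wedge\neg\ell\wedge C)$ isometrically into $S(F\wedge\ell)$. If $F$ is separated, it follows that $Y(F\wedge\ell)\geq Y(F\wedge\neg\ell\wedge C)$. Subadditivity of $w$ gives $Y(F)\leq\ln2+\max\{Y(F\wedge\ell),Y(F\wedge\neg\ell)\}$. Therefore,
\begin{equation}\label{eqLoss2}
\Lambda(F,\ell)\leq\ln2+\sum_{i=1}^r\Lambda(F\wedge\neg\ell\wedge a_1\wedge\cdots\wedge a_{i-1},\,a_i),
\end{equation}
which is trivially true if $F$ is not separated. The formula in the $i$th term has the same solutions as
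$$\Phi^{-(U\cup\{v\})}\wedge(R\wedge\neg\ell\wedge C'\wedge a_1\wedge\cdots\wedge a_{i-1}).$$
Given $r,C',a_1,\ldots,a_{i-1}$, this formula is of the type under consideration, and $a_i$ is an independent random $(k-1)$-clause that avoids $U\cup\{v\}$. The lengths of $C,C'$ are Poisson with mean at most $d$, so they exceed $\ln n$ with probability $o(n^{-2})$. Squaring (\ref{eqLoss2}) and applying Cauchy--Schwarz and (\ref{eqLoss1}), we find for $s\leq\sqrt n/2$ that
$$M(s)\leq2+2(d^2+d)\big(5+k^{-k}M(s+3k\ln n)\big)\leq K_1+\tfrac12M(s+3k\ln n),$$
where $K_1$ depends on $k$ only. Iterate this $\lceil3\ln n\rceil$ times and use $M\leq n^2$. The result is $M(n^{1/3})\leq2K_1+1$. Together with (\ref{eqLoss1}) this proves the proposition.
\end{proof}

\section{The contraction}\label{Sec_contr}

\subsection{Overview}
In Section~\ref{Sec_cavity} we split the set of clusters into {\em sectors} within which the marginals of random literals are nearly independent. We then have to show that all sectors have the same surveys. The present section supplies the necessary inequality. It involves no limit in $n$.

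A {\em sector model} consists of a number $m\in(0,1]$, a probability measure $\nu$ on a finite set $\Omega$, and finitely supported surveys $P_{\omega,\ell}$ for all $\omega\in\Omega$ and all literals $\ell$. We require that $P_{\omega,\neg\ell}$ is the image of $P_{\omega,\ell}$ under $\mu\mapsto1-\mu$, that $P_{\omega,\ell}(\{1\})>0$, and that for a uniformly random literal $\ell$
\begin{equation}\label{eqBalanced}
\E_\ell\|P_{\omega,\ell}-P^\circ\|\leq2k^{-3}\qquad\text{for every }\omega\in\Omega.
\end{equation}
We write $\av\cdot_\nu$ for the average over two independent samples $\omega,\omega'$ from $\nu$.

Let $P=(P_\omega)_\omega$ be a family of finitely supported surveys other than $\delta_0$. Define
$$\dd Q_\omega(\mu)=\mu^m\dd P_\omega(\mu),\qquad z_\omega=\|Q_\omega\|,\qquad\hat Q_\omega=Q_\omega/z_\omega,\qquad\bar z=\av{z_\omega}_\nu,$$
and let $\nu^P$ be $\nu$ tilted by $z_\omega$. We measure the dependence of $P_\omega$ on $\omega$ by
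$$\Delta(\nu,P)=\frac{\av{D(Q_\omega,Q_{\omega'})^2}_\nu}{\bar z},\qquad\text{where}\quad
D(Q,Q')=\Big\|\frac Q{\sqrt{\|Q\|}}-\frac{Q'}{\sqrt{\|Q'\|}}\Big\|.$$
Let $\Delta(\nu)=\E_\ell\Delta(\nu,P_{\cdot,\ell})$.

In this section a {\em random clause} $a$ is a tuple of $k-1$ independent uniform literals $\ell_i$. Let $P_{\omega,a}$ be the law of $1-\prod_i(1-\mu_i)$ for independent $\mu_i$ with laws $P_{\omega,\ell_i}$. For a list $C$ of clauses let $\nu^C$ be $\nu$ tilted by $\prod_{a\in C}z_{\omega,a}$. Replacing $\nu$ by $\nu^C$ yields another sector model.

To mimic the addition of a variable, take two independent lists $C,C'$ of $\Po(d)$ random clauses. Given $\omega$, draw independent $\mu_a$ from $P_{\omega,a}$ and set $A=\prod_{a\in C}\mu_a$, $B=\prod_{a\in C'}\mu_a$. Tilt the joint law of $\omega$ and the $\mu_a$ by $(A+B)^m$. Let $\nu_*$ be the resulting law of $\omega$, and let $P_{\omega,*}$ be the resulting law of $A/(A+B)$ given $\omega$.

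\begin{proposition}\label{Prop_contr}
Every sector model satisfies $\E\,\Delta(\nu_*,P_{\cdot,*})\leq2^{-k/2}\,\E[(1+|C|/d)\,\Delta(\nu^C)]$.
\end{proposition}

\subsection{Properties of $\Delta$}
Let $Q,Q'$ have masses $q,q'$. Then
\begin{gather}
|\sqrt q-\sqrt{q'}|\leq D(Q,Q'),\qquad
\tfrac12\sqrt q\,\|\hat Q-\hat Q'\|\leq D(Q,Q')\leq|\sqrt q-\sqrt{q'}|+\sqrt q\,\|\hat Q-\hat Q'\|,\label{eqD1}\\
\tfrac12D(Q,Q')\leq\frac{\|Q-Q'\|}{\sqrt{\max\{q,q'\}}}\leq2D(Q,Q').\label{eqD2}
\end{gather}
Indeed, (\ref{eqD1}) is the triangle inequality. For (\ref{eqD2}) assume that $q\geq q'$ and write
$$Q-Q'=\sqrt q\,(Q/\sqrt q-Q'/\sqrt{q'})+(\sqrt q-\sqrt{q'})\,Q'/\sqrt{q'}.$$
The norm of the last term is at most $\sqrt q\,D(Q,Q')$, and also at most $q-q'\leq\|Q-Q'\|$.

Let $H(\nu,\nu')^2=\sum_\omega(\sqrt{\nu(\omega)}-\sqrt{\nu'(\omega)})^2$. If $\nu'$ is $\nu$ tilted by a function $z$ with mean $\bar z$, then
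\begin{equation}\label{eqHell}
H(\nu,\nu')^2=2-2\big\langle\sqrt{z_\omega/\bar z}\big\rangle_\nu\leq2-2\big\langle\sqrt{z_\omega/\bar z}\big\rangle_\nu^2=\big\langle(\sqrt{z_\omega}-\sqrt{z_{\omega'}})^2\big\rangle_\nu/\bar z.
\end{equation}

\begin{lemma}\label{Lemma_Delta}
Let $\Delta=\Delta(\nu,P)$ and $\Sigma=\langle\|\hat Q_\omega-\hat Q_{\omega'}\|^2\rangle_{\nu^P}$.
\begin{enumerate}
\item We have $\Delta\leq4$, $H(\nu,\nu^P)^2\leq\Delta$, $\Sigma\leq16\Delta$ and $\Delta\leq8H(\nu,\nu^P)^2+8\Sigma$.
\item The number $\bar z\Delta$ is a uniformly continuous function of $m\in[\eta,1]$ and of the joint law $\nu(\omega)P_\omega(\mu)$ in total variation, with a modulus that does not depend on $\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first bound holds because $D^2\leq2q+2q'$, and the second by (\ref{eqHell}) and (\ref{eqD1}). Passing through an independent sample from $\nu$ gives $\Sigma\leq4\langle z_\omega\|\hat Q_\omega-\hat Q_{\omega'}\|^2\rangle_\nu/\bar z\leq16\Delta$. For any probability measure $\rho$, (\ref{eqD1}) yields
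$$\Delta\leq4\av{D(Q_\omega/\bar z,\rho)^2}_\nu\leq8H(\nu,\nu^P)^2+8\langle\|\hat Q_\omega-\rho\|^2\rangle_{\nu^P}.$$
Averaging over $\rho=\hat Q_{\omega'}$, with $\omega'$ drawn from $\nu^P$, proves the fourth bound.

For (2) let $G_\omega=\nu(\omega)Q_\omega$ and $\tilde G_\omega=G_\omega/\sqrt{\|G_\omega\|}$, which is $0$ if $\nu(\omega)=0$. Then $\sqrt{\bar z\Delta}$ is the $\ell^2$-norm of the array $\|\sqrt{\nu(\omega')}\tilde G_\omega-\sqrt{\nu(\omega)}\tilde G_{\omega'}\|$. Hence it is $2$-Lipschitz in each of $\sqrt\nu$ and $\tilde G$ with respect to $\ell^2$. Finally, $H(\nu,\nu')^2\leq\|\nu-\nu'\|$, (\ref{eqD2}) gives $\sum_\omega\|\tilde G_\omega-\tilde G'_\omega\|^2\leq8\sum_\omega\|G_\omega-G'_\omega\|$, and $|\mu^m-\mu^{m'}|\leq|m-m'|/\eta$.
\end{proof}

\subsection{From literals to clauses}

\begin{lemma}\label{Lemma_clause}
For a random clause $a$, both $\E\,\Delta(\nu,P_{\cdot,a})$ and $\E\av{\|P_{\omega,a}-P_{\omega',a}\|^2}_\nu$ are at most $k^54^{-k}\Delta(\nu)$.
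\end{lemma}
\begin{proof}
Since $\mu^m+(1-\mu)^m\geq1$, we have $\|P_{\omega,\ell}-P_{\omega',\ell}\|\leq\|Q_{\omega,\ell}-Q_{\omega',\ell}\|+\|Q_{\omega,\neg\ell}-Q_{\omega',\neg\ell}\|$. All masses are at most one, so (\ref{eqD2}) implies
\begin{equation}\label{eqTV}
\E_\ell\av{\|P_{\omega,\ell}-P_{\omega',\ell}\|^2}_\nu\leq16\Delta(\nu).
\end{equation}

Fix $\omega,\omega'$ and switch the surveys of $\ell_1,\ldots,\ell_{k-1}$ from $\omega$ to $\omega'$ one at a time. Consider the step in which $\ell_j$ is switched. For $i\neq j$ let $P_i$ be the current survey of $\ell_i$, let $z_i=\int\mu^m\dd P_i$, and let $u_i=1-P_i(\{1\})$. Put
$$D_j=D(Q_{\omega,\ell_j},Q_{\omega',\ell_j}),\qquad e_j=\|P_{\omega,\ell_j}-P_{\omega',\ell_j}\|.$$
If $\mu_i=1$ for some $i\neq j$, then $\mu_a=1-\prod_h(1-\mu_h)$ equals $1$ regardless of $\mu_j$, and the switch has no effect. Hence the law of $\mu_a$ changes by at most $e_j\prod_{i\neq j}u_i$ in norm. By (\ref{eqBalanced}), the $u_i^2$ are independent with mean at most $\frac14+2k^{-3}$. Thus the second assertion follows from Cauchy--Schwarz and (\ref{eqTV}).

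As $\mu_a^m\leq\sum_i\mu_i^m$, the same step changes the measure $Q$ of the clause by at most
$$\|Q_{\omega,\ell_j}-Q_{\omega',\ell_j}\|\prod_{i\neq j}u_i+e_j\sum_{i\neq j}z_i\prod_{h\neq i,j}u_h.$$
As $\mu_a\geq\mu_i$ for all $i$, the larger of its masses before and after the step is at least each of $z_{\omega,\ell_j}$, $z_{\omega',\ell_j}$ and the $z_i$. So (\ref{eqD2}) and the triangle inequality give
\begin{equation}\label{eqHybrid}
D(Q_{\omega,a},Q_{\omega',a})\leq\sum_j\Big(4D_j\prod_{i\neq j}u_i+2e_j\sum_{i\neq j}\sqrt{z_i}\prod_{h\neq i,j}u_h\Big).
\end{equation}
There are at most $k^2$ terms. We square, apply Cauchy--Schwarz, divide by $\bar z_a\geq\max_i\bar z_{\ell_i}$ and take expectations. In each term we first average the factors $u^2$ with $\omega,\omega'$ fixed, which yields at most $2\cdot4^{3-k}$. Up to a constant factor, what remains is either $\E\langle D_j^2/\bar z_{\ell_j}\rangle_\nu=\Delta(\nu)$ or $\E\langle e_j^2z_i/\bar z_{\ell_i}\rangle_\nu$. Using $e_j\leq2$ and $x\leq2+2(\sqrt x-1)^2$, we bound the latter by
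$$2\E\langle e_j^2\rangle_\nu+8\,\E_\ell H(\nu,\nu^{P_{\cdot,\ell}})^2\leq40\Delta(\nu).$$
Altogether $\E\Delta(\nu,P_{\cdot,a})$ is at most an absolute constant times $k^44^{-k}\Delta(\nu)$.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_contr}}
Tilting by $(A+B)^m$ and then by $(A/(A+B))^m$ amounts to tilting by $A^m$. Hence $\nu_*$ tilted by $z_{\omega,*}$ is $\nu^C$. Moreover, $\hat Q_{\omega,*}$ is the law of $A/(A+B)$ when the $\mu_a$ are independent, with laws $\hat Q_{\omega,a}$ for $a\in C$ and $P_{\omega,a}$ for $a\in C'$. Let $\Sigma=\langle\|\hat Q_{\omega,*}-\hat Q_{\omega',*}\|^2\rangle_{\nu^C}$.

The function $\kappa(\mu)=1/(\mu^m+(1-\mu)^m)$ takes values in $[1/2,1]$ and satisfies $(A+B)^m=(A^m+B^m)\kappa(A/(A+B))$. Let $\tilde\nu$ be $\nu^C$ tilted by $\int\kappa\,\dd\hat Q_{\omega,*}$, and define $\tilde\nu'$ by exchanging $C$ and $C'$. Then $\nu_*$ is a convex combination of $\tilde\nu$ and $\tilde\nu'$, and (\ref{eqHell}) shows that $H(\tilde\nu,\nu^C)^2\leq\Sigma$. By the convexity of $H^2$,
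$$H(\nu_*,\nu^C)^2\leq H(\tilde\nu,\nu^C)^2+2H(\tilde\nu',\nu^{C'})^2+2H(\nu^C,\nu^{C'})^2.$$
Since $C,C'$ are exchangeable, Lemma~\ref{Lemma_Delta} yields
\begin{equation}\label{eqC1}
\E\,\Delta(\nu_*,P_{\cdot,*})\leq16\,\E[H(\nu^C,\nu^{C'})^2]+32\,\E\Sigma.
\end{equation}

Because $C,C'$ are independent and identically distributed, the first expectation on the right is a variance. The Poincar\'e inequality and Lemmas~\ref{Lemma_Delta} and~\ref{Lemma_clause} give
\begin{equation}\label{eqC2}
\E[H(\nu^C,\nu^{C'})^2]=2\sum_\omega\Var\sqrt{\nu^C(\omega)}\leq2d\,\E[H(\nu^C,\nu^{C+a})^2]\leq k^62^{-k}\,\E\Delta(\nu^C).
\end{equation}

To bound $\Sigma$ we use that the new variable is rarely free. Fix $\omega,\omega'$ and let $f_b=1-\min\{P_{\omega,b}(\{0\}),P_{\omega',b}(\{0\})\}$. If $\mu_b=0$ for some $b\in C'$, then $A/(A+B)=1$, since $A>0$ under the tilted laws. Switching one clause at a time, we obtain
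\begin{equation}\label{eqC3}
\|\hat Q_{\omega,*}-\hat Q_{\omega',*}\|\leq\sum_{a\in C}\|\hat Q_{\omega,a}-\hat Q_{\omega',a}\|\prod_{b\in C'}f_b+\sum_{a\in C'}\|P_{\omega,a}-P_{\omega',a}\|\prod_{b\in C'-a}f_b.
\end{equation}
By (\ref{eqBalanced}), a random clause $b$ has $\E[1-f_b]\geq(\frac12-2k^{-3})^{k-1}$. Hence (\ref{eqWindow}) implies that for all $\omega,\omega'$
$$\E\prod_{b\in C'}f_b=\exp(-d\,\E[1-f_b])\leq2^{-0.9k},\qquad\E\Big[(1+|C'|)\prod_{b\in C'}f_b\Big]\leq(1+d)2^{-0.9k}.$$
Now square (\ref{eqC3}) and average over $\omega,\omega'$ drawn from $\nu^C$, which does not depend on $C'$. By Cauchy--Schwarz and Mecke's formula,
$$\E\Sigma\leq2d\,2^{-0.9k}\,\E\Big[(1+|C|)\langle\|\hat Q_{\omega,a}-\hat Q_{\omega',a}\|^2\rangle_{\nu^{C+a}}+(1+d)\av{\|P_{\omega,a}-P_{\omega',a}\|^2}_{\nu^C}\Big].$$
By Lemma~\ref{Lemma_Delta} the first average is at most $16\Delta(\nu^C,P_{\cdot,a})$. So Lemma~\ref{Lemma_clause} and $d\leq k2^{k-1}$ give
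$$\E\Sigma\leq k^82^{-0.9k}\,\E[(1+|C|/d)\Delta(\nu^C)].$$
Together with (\ref{eqC1}) and (\ref{eqC2}) this proves the proposition. \qed

\section{The cavity computation}\label{Sec_cavity}

In this section we prove Proposition~\ref{Prop_drift}. Fix a sequence of pairs $(N,n)$ with $N\to\infty$ and $n_0<n\leq N$ such that $n-1$ is good. It suffices to prove the assertion along a subsequence. Throughout we use the weight $w=w_n$. For random quantities $o(\cdot)$ refers to convergence in probability, and {\em bounded below} means that the reciprocal is bounded in probability. We repeatedly use the following observation. If two random probability measures are $o(1)$-close in total variation, then they remain so after tilting by a bounded function whose integral is bounded below.

\subsection{Adding a variable}
For fixed $j\geq0$ obtain $F_j$ from $\Phi_n$ by deleting the last $j$ variables and their clauses. Write $\av\cdot_j$ for the average over a cluster $\gamma$ drawn from $\nu_{F_j}$, and let
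$$m_j=g'\Big(\frac{\av{\ln|\gamma|}_j-\phi\cdot(n-n_0)}N\Big)\in[\eta,1].$$
Let $\mu_\gamma(\ell)$ be the fraction of $\gamma$ that satisfies $\ell$. For a clause $a$ put $\mu_\gamma(a)=1-\prod_{\ell\in a}(1-\mu_\gamma(\ell))$.

\begin{lemma}\label{Lemma_basic}
Fix $j,r\geq1$. Draw $\gamma$ from $\nu_{F_j}$ and let $\ell_1,\ldots,\ell_r$ be independent random literals on the variables of $F_j$.
\begin{enumerate}
\item W.h.p.\ $F_j$ is separated and $\ln\Xi(F_j)\geq L+\eta N/2$.
\item We have $\ln|\gamma|=\av{\ln|\gamma|}_j+o(N)$ and $w(x|\gamma|)/w(|\gamma|)=x^{m_j}+o(1)$ uniformly in $x\in[0,2]$.
\item W.h.p.\ the truth values of $\ell_1,\ldots,\ell_r$ are independent under the uniform distribution on $\gamma$. The denominators of the fractions $\mu_\gamma(\ell_i)$ are bounded in probability.
\item The average $\av{\prod_i\mu_\gamma(\ell_i)^{m_j}}_j$ is bounded below.
\end{enumerate}
\end{lemma}
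\begin{proof}
Separation follows from Lemma~\ref{Lemma_sep}. Since $\lambda_{n-1}\geq\lambda_n$, we can couple $\Phi_{n-1}$ so that it contains $F_1$. Further, $1\leq w_{n-1}/w_n\leq\mathrm e$. Thus (\ref{eqRich}) gives $\ln\Xi(F_1)\geq3\eta N-1$ w.h.p. If $F_j$ and $F_{j+1}$ are separated, then dropping the last variable maps distinct clusters of $F_j$ into distinct clusters of $F_{j+1}$, whence $\Xi(F_j)\leq2\Xi(F_{j+1})$. This proves (1).

The derivative of $\av{\ln|\gamma|}_j\in[0,N]$ with respect to $t$ is the variance of $\ln|\gamma|$. The mean of this variance over $t$ is therefore at most $N^{3/2}$. So the second part of (2) follows from (\ref{eqg}) for $x$ bounded away from zero. For small $x$ both sides are at most $x^\eta$.

Assertion (3) follows from Proposition~\ref{Prop_cluster} and (\ref{eqProduct}). By (2) and (3), the average in (4) equals $\Xi(F_j\wedge\ell_1\wedge\cdots\wedge\ell_r)/\Xi(F_j)+o(1)$. This ratio is bounded below by (1) and $r$ applications of Proposition~\ref{Prop_loss}.
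\end{proof}

Let $v$ be the last variable of $F_j$. Let $C$ and $C'$ list the clauses of $F_j$ that contain $\neg v$ and $v$, respectively, with that literal removed. These lists are independent of $F_{j+1}$. Up to $o(1)$ in total variation they have the same distribution as in Section~\ref{Sec_contr}. For a cluster $\gamma$ of $F_{j+1}$ let $\gamma^+$ be the set of solutions of $F_j$ that extend a member of $\gamma$, and let
$$A_\gamma=\prod_{a\in C}\mu_\gamma(a),\qquad B_\gamma=\prod_{a\in C'}\mu_\gamma(a).$$

\begin{lemma}\label{Lemma_step}
Fix $j\geq0$ and let $\nu'$ be $\nu_{F_{j+1}}$ tilted by $(A_\gamma+B_\gamma)^{m_{j+1}}$.
\begin{enumerate}
\item We have $\Xi(F_j)/\Xi(F_{j+1})=\av{(A_\gamma+B_\gamma)^{m_{j+1}}}_{j+1}+o(1)$, and this is bounded below.
\item The image of $\nu'$ under $\gamma\mapsto\gamma^+$ is $o(1)$-close to $\nu_{F_j}$. Moreover, $m_j=m_{j+1}+o(1)$.
\item For $\gamma$ drawn from $\nu'$ we have $\mu_{\gamma^+}(v)=A_\gamma/(A_\gamma+B_\gamma)$ w.h.p. The number of other variables $x$ with $\mu_{\gamma^+}(x)\neq\mu_\gamma(x)$ is bounded in probability.
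\end{enumerate}
\end{lemma}
\begin{proof}
If both formulas are separated, then the clusters of $F_j$ are the non-empty sets $\gamma^+$. Draw $\gamma$ from $\nu_{F_{j+1}}$. By Lemma~\ref{Lemma_basic}(3), w.h.p.\ exactly $A_\gamma|\gamma|$ members of $\gamma^+$ set $v$ to true and $B_\gamma|\gamma|$ set it to false. By (\ref{eqProduct}), the marginals can change only in the components that meet $C$ or $C'$, whose total size is bounded in probability. Now Lemma~\ref{Lemma_basic}(2) gives
$$\av{\big|w(|\gamma^+|)/w(|\gamma|)-(A_\gamma+B_\gamma)^{m_{j+1}}\big|}_{j+1}=o(1),$$
both terms being at most $2$. Since $\mu_\gamma(a)\geq\mu_\gamma(\ell)$ for $\ell\in a$, the normaliser of $\nu'$ is bounded below by Lemma~\ref{Lemma_basic}(4). This proves all claims except the one on $m_j$. That one holds because $A_\gamma+B_\gamma$ is bounded below under $\nu'$, so that $\ln|\gamma^+|=\av{\ln|\gamma|}_{j+1}+o(N)$.
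\end{proof}

\subsection{Sectors}
Fix $j\geq1$. Let $\hat\mu_\gamma(\ell)=\mu_\gamma(\ell)$ if this fraction has denominator at most $N$, and let $\hat\mu_\gamma(\ell)=1/2$ otherwise. Choose $\theta\in\{0,\ldots,\lfloor\sqrt N\rfloor\}$ uniformly, and choose variables $y_1,y_2,\ldots$ of $F_j$ uniformly and independently. The {\em sector} of a cluster is $\omega(\gamma)=(\hat\mu_\gamma(y_1),\ldots,\hat\mu_\gamma(y_\theta))$. Let $\nu_j$ be its law under $\nu_{F_j}$.

\begin{lemma}\label{Lemma_sector}
There is a sector model $(m_j,\nu_j,P^j)$, determined by $F_j,t,y_1,\ldots,y_\theta$ in a way that respects renaming and negating variables, with the following property. For fixed $r$ and independent random literals $\ell_1,\ldots,\ell_r$, the law of $(\omega(\gamma),\mu_\gamma(\ell_1),\ldots,\mu_\gamma(\ell_r))$ under $\nu_{F_j}$ is $o(1)$-close to $\nu_j(\omega)\bigotimes_iP^j_{\omega,\ell_i}$.
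\end{lemma}
\begin{proof}
If the event in Lemma~\ref{Lemma_basic}(1) fails, we use a single sector with all surveys equal to $P^\circ$. Otherwise, start by letting $P^j_{\omega,\ell}$ be the law of $\hat\mu_\gamma(\ell)$ given $\omega(\gamma)=\omega$. The vector $X=(\hat\mu_\gamma(\ell_1),\ldots,\hat\mu_\gamma(\ell_{i-1}))$ has entropy $O(\ln N)$. By the chain rule for mutual information,
$$\sum_{s\geq0}I\big(X;\hat\mu_\gamma(y_{s+1})\,\big|\,\hat\mu_\gamma(y_1),\ldots,\hat\mu_\gamma(y_s)\big)=O(\ln N).$$
Since $y_{s+1}$ has the same distribution as the variable of $\ell_i$, we get $\E\,I(X;\hat\mu_\gamma(\ell_i)\mid\omega)=O(N^{-1/2}\ln N)$. Pinsker's inequality and Lemma~\ref{Lemma_basic}(3) now yield the asserted approximation.

It remains to enforce the axioms of a sector model. There are $\exp(o(N))$ sectors, while every cluster has mass at most $\exp(-\eta N)$. Hence, outside a set of sectors of mass $o(1)$, every cluster has conditional mass at most $\eps$. By Proposition~\ref{Prop_cluster} we may also assume that the conditional mean fraction of free variables is at most $2\eps$. A survey $P$ with mean $p$ satisfies $\|P-P^\circ\|\leq|2p-1|+3P((0,1))$, and passing from $\mu$ to $\hat\mu$ does not affect the left side. So Lemma~\ref{Lemma_unbiased} gives $\E_\ell\|P^j_{\omega,\ell}-P^\circ\|\leq\sqrt{3\eps}+6\eps\leq2k^{-3}$ in these sectors. In the exceptional sectors we replace all surveys by $P^\circ$. Finally, we replace every survey $P$ by $(1-1/N)P+P^\circ/N$. These changes cost $o(1)$ in total variation.
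\end{proof}

\begin{proposition}\label{Prop_indep}
Let $P_\ell$ be the law of $\mu_\gamma(\ell)$ under $\nu_{F_1}$. For fixed $r$ and independent random literals $\ell_1,\ldots,\ell_r$, the joint law of $\mu_\gamma(\ell_1),\ldots,\mu_\gamma(\ell_r)$ under $\nu_{F_1}$ is $o(1)$-close to $\bigotimes_iP_{\ell_i}$.
\end{proposition}
\begin{proof}
Let $R_i$ be an independent list of $i$ random clauses as in Section~\ref{Sec_contr}, and let
$$\Delta^*=\sup_{j\geq1,\ i\geq0}\ \limsup_{N\to\infty}\ \E\,\Delta(\nu_j^{R_i})\leq4.$$
Fix $i,j$, write $R=R_i$, and let $v$ be the last variable of $F_j$. By symmetry, $\E\Delta(\nu_j^R)=\E\Delta(\nu_j^R,P^j_{\cdot,v})$. W.h.p.\ $v$ occurs neither in $R$ nor among $y_1,\ldots,y_\theta$. Thus we may use the same $R$ and the same $y_1,\ldots,y_\theta$ for $F_j$ and $F_{j+1}$.

Consider the joint law under $\nu_{F_j}$ of the sector, the marginal of $v$ and the marginals of the literals in $R$. By Lemma~\ref{Lemma_sector} and symmetry, it is $o(1)$-close to
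$$\nu_j(\omega)\,P^j_{\omega,v}\otimes\bigotimes_{\ell\in R}P^j_{\omega,\ell}.$$
On the other hand, Lemma~\ref{Lemma_step}(3) shows that w.h.p.\ $\gamma$ and $\gamma^+$ have the same sector and the same marginals on $R$. Hence, by Lemma~\ref{Lemma_step} and by Lemma~\ref{Lemma_sector} applied to the literals of $C,C',R$ in $F_{j+1}$, the same law is $o(1)$-close to
$$(\nu_{j+1})_*(\omega)\,P^{j+1}_{\omega,*}\otimes\bigotimes_{\ell\in R}P^{j+1}_{\omega,\ell}.$$
Tilt these two measures by $\prod_{a\in R}\mu_a^m$ with $m=m_j$ and $m=m_{j+1}=m_j+o(1)$, respectively, and forget the marginals on $R$. It follows that $\nu_j^R(\omega)P^j_{\omega,v}$ and $(\nu_{j+1}^R)_*(\omega)P^{j+1}_{\omega,*}$ are $o(1)$-close. Here the normalisers, and also the numbers $\bar z$ of these two laws, are bounded below by Lemma~\ref{Lemma_basic}(4). Therefore, Lemma~\ref{Lemma_Delta}(2) and Proposition~\ref{Prop_contr} give
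$$\E\Delta(\nu_j^R)=\E\Delta\big((\nu_{j+1}^R)_*,P^{j+1}_{\cdot,*}\big)+o(1)\leq2^{-k/2}\,\E\big[(1+|C|/d)\,\Delta(\nu_{j+1}^{R+C})\big]+o(1).$$
Conditioning on $|C|$ and using dominated convergence, we obtain $\Delta^*\leq2^{1-k/2}\Delta^*$. Hence $\Delta^*=0$.

In particular, (\ref{eqTV}) shows that $\E\langle\|P^1_{\omega,\ell}-P^1_{\omega',\ell}\|^2\rangle_{\nu_1}=o(1)$ for a random literal $\ell$. The assertion now follows from Lemma~\ref{Lemma_sector}.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop_drift}}
Let $\pi_N$ be the empirical distribution of the surveys $P_\ell$ over all literals on the variables of $F_1$. By compactness we may pass to a subsequence along which $(\pi_N,m_1)$ converges in distribution to a random pair $(\pi,m)$, where $m\geq\eta$.

\begin{lemma}\label{Lemma_limit}
Almost surely $\pi$ belongs to $\cP$, is frozen, and satisfies $\cT_{\alpha,m}(\pi)=\pi$.\end{lemma}
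\begin{proof}
Let $\ell$ be a random literal. By Lemma~\ref{Lemma_basic}, $\Lambda(F_1,\ell)$ converges in distribution to $-\ln\int\mu^m\dd P$, with $P$ drawn from $\pi$. This limit has a finite mean by Proposition~\ref{Prop_loss}. As $\int\mu\,\dd P\geq(\int\mu^m\dd P)^{1/m}$, we get $\pi\in\cP$. Averaging (\ref{eqBalanced}) over the sectors gives $\int\|P-P^\circ\|\,\dd\pi_N\leq2k^{-3}+o(1)$. Since the norm is weakly lower semicontinuous, $\pi$ is frozen.

Let $P'_\ell$ and $\pi'_N$ be the surveys of $F_0=\Phi_n$ and their empirical distribution. By Lemma~\ref{Lemma_step}, we pass from $F_1$ to $F_0$ by tilting with a function of the marginals on $C,C'$. By Proposition~\ref{Prop_indep}, this changes the survey of a random literal of $F_1$ by $o(1)$ only. Hence $(\pi_N',m_0)$ is $o(1)$-close to $(\pi_N,m_1)$. The same two statements show that $P'_{x_n}$ is $o(1)$-close to the survey $P^*$ built from independent samples of $\pi_N$. Moreover, $P^*$ depends continuously on these samples and on $m$ wherever its normaliser is positive. The law of $\Phi_n$ is invariant under renaming and negating variables, so for continuous $f,\psi$
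$$\E[f(\pi_N',m_0)\,\psi(P'_{x_n})]=\E\Big[f(\pi_N',m_0)\int\psi\,\dd\pi_N'\Big].$$
In the limit this reads $\E[f(\pi,m)\int\psi\,\dd\cT_{\alpha,m}(\pi)]=\E[f(\pi,m)\int\psi\,\dd\pi]$. As $f,\psi$ are arbitrary, $\cT_{\alpha,m}(\pi)=\pi$ almost surely.
\end{proof}

We can obtain $\Phi_{n-1}$ from $F_1$ by adding a list $C''$ of random $k$-clauses whose length is Poisson with mean
$$(\lambda_{n-1}-\lambda_n)2^k\binom{n-1}k=(k-1)\alpha+o(1).$$
Let $X=Y_n(\Phi_n)-Y_n(F_1)$ and $X'=Y_{n-1}(\Phi_{n-1})-Y_n(F_1)$. Both are $O(N)$. Outside an event of exponentially small probability all formulas involved are separated, and then
$$Y_n(F_1\wedge C)-Y_n(F_1)\leq X\leq\ln2,\qquad Y_n(F_1\wedge C'')-Y_n(F_1)\leq X'\leq1.$$
The lists $C,C''$ are longer than $\ln n$ with probability $o(n^{-2})$. Adding their clauses one at a time and applying Proposition~\ref{Prop_loss}, we see that $X$ and $X'$ have bounded second moments.

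By Lemma~\ref{Lemma_basic}(2) we have $w_{n-1}(x|\gamma|)/w_n(|\gamma|)=\exp(m_1\phi)\,x^{m_1}+o(1)$ uniformly in $x\in[0,1]$. So Lemmas~\ref{Lemma_basic} and~\ref{Lemma_step} show that w.h.p.\ the truncation at $L$ is inactive and that
$$X=\ln\av{(A_\gamma+B_\gamma)^{m_1}}_1+o(1),\qquad X'=m_1\phi+\ln\Big\langle\prod_{a\in C''}\mu_\gamma(a)^{m_1}\Big\rangle_1+o(1).$$
By Proposition~\ref{Prop_indep}, we may evaluate these averages as if the marginals were drawn independently from their surveys. The surveys themselves are independent samples from $\pi_N$. Hence $X,X'$ converge in distribution to the corresponding expressions for $(\pi,m)$. Uniform integrability now yields
$$\E Y_n(\Phi_n)-\E Y_{n-1}(\Phi_{n-1})=\E[X-X']\longrightarrow\E[\cB_\alpha(\pi,m)-m\phi].$$
By Lemma~\ref{Lemma_limit} and the definition of $\phi$, the right side is non-negative. \qed

\end{document}
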